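\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\title[Linear and non-linear inverse scattering]{Inverse scattering for linear and non-linear wave equations on Lorentzian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the equation $\square_gu+F(x,u)=0$ on a globally hyperbolic space-time with an asymptotically Minkowskian infinity. We show that its scattering functionals determine the domain of outer communications, the metric, and the function $F$ near $u=0$, up to the conformal gauge, in two situations. In the first, $F$ is nowhere linear. This includes $F=du+au^\kappa$ with any $\kappa\ge2$ and $a\neq0$ on a dense set. In the second, past time-like infinity is regular and $F$ is arbitrary. In particular, linear scattering determines every globally hyperbolic Schwartz class perturbation of the Minkowski metric up to isometry, with no assumption of smallness and no assumption on conjugate points. An example shows that uniqueness can fail when neither hypothesis holds, even if the whole space-time is visible from infinity.
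\end{abstract}

\maketitle
\tableofcontents

\section{Introduction: inverse scattering with and without a non-linearity}

We ask how much of a space-time can be seen from infinity. Waves are sent in from past light-like infinity and recorded at future light-like infinity, and the task is to find the manifold and the coefficients of the wave equation. The boundary control method, which is the standard tool for time-independent coefficients, rests on a unique continuation property that can fail when the coefficients depend smoothly on time \cite{Alinhac}. Two other methods have been developed for that case.

The first uses a non-linearity. Kurylev, Lassas and Uhlmann \cite{KLU} showed that the interaction of waves reveals the conformal class of the metric. Later works recover potentials and non-linear terms \cite{CLZ,FO,HUZ,LLPT,LUW} and allow disjoint sources and receivers \cite{FLO}. For scattering data, Alexakis, Isozaki, Lassas and Tyni \cite{AILT} considered the equation $\square_gu+du+au^\kappa=0$ on a manifold with an asymptotically Minkowskian infinity. They recovered $g$ and $a$ up to the conformal gauge, assuming that $\kappa\ge4$ and that $a$ vanishes nowhere. They did not recover $d$, and they left the linear problem open. Hintz, S\'a Barreto, Uhlmann and Zhang \cite{HSUZ} recovered the conformal class for analytic non-linearities, including quadratic and cubic ones, on non-trapping diamonds in $\R^4$ with a different structure at space-like infinity.

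The second method applies to linear equations. It uses weighted energy estimates for waves with a smooth front, as in \cite{KRS}. Oksanen, Rakesh and Salo proved that the Minkowski metric is rigid \cite{ORS1}. They then proved that two compactly supported perturbations of it with the same Cauchy data are isometric if one of them is small, or satisfies certain simplicity conditions \cite{ORS2}. Filippas and Oksanen \cite{FiO} recover a potential when the metric is known and the region is foliated by smooth light cones; see also \cite{AFO}. The hypotheses of \cite{FiO,ORS2} exclude caustics of the waves that are used.

Our first goal is to remove the restrictions on the non-linearity in \cite{AILT} and to recover the whole equation. Our second goal is to decide whether a non-linearity is needed at all. Thus we consider the following question.

\medskip
{\it Inverse scattering problem:} For which $F$ do the scattering functionals of $\square_gu+F(x,u)=0$ determine the equation, up to its gauge, in the whole region that communicates with infinity?

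\subsection{A model case: perturbations of the Minkowski space}

We write $x=(t,y)\in\R^{1+3}$, $\eta=-dt^2+dy^2$ and $\square_g=\operatorname{div}_g\operatorname{grad}_g$. The scattering functionals assign to a small incoming radiation field the values of the outgoing one; see Definition \ref{def:S}. In the next theorem the coefficients $a_j$ may vanish anywhere, or identically.

\begin{theorem}\label{thm:mink}
Let $g_1,g_2$ be globally hyperbolic metrics on $\R^{1+3}$. Assume that $g_j-\eta$ and $a_j$ are of Schwartz class, and let $\kappa\ge2$ be an integer. If the scattering functionals of the equations $\square_{g_j}u+a_ju^\kappa=0$ agree, then there is a diffeomorphism $\Psi$ of $\R^{1+3}$ with $g_1=\Psi^*g_2$ and $a_1=\Psi^*a_2$.
\end{theorem}

In dimension $1+3$, this removes the smallness assumption from the result \cite[Theorem 1.2]{ORS2} on the Lorentzian Calder\'on problem.

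\begin{corollary}\label{cor}
Let $g_1,g_2$ be globally hyperbolic metrics on $\R^{1+3}$ that equal $\eta$ outside $\mathcal B=[-T,T]\times\{|y|\le1\}$. If the smooth solutions of $\square_{g_j}u=0$ in $\mathcal B$ have the same set of Cauchy data on $\p\mathcal B$ for $j=1,2$, then $g_1=\Psi^*g_2$ for a diffeomorphism $\Psi$ that is the identity outside $\mathcal B$.
\end{corollary}

\subsection{Asymptotically Minkowskian infinities and scattering functionals}

We use the setting of \cite{AILT}. Let $\cC=\R\times\mathbb S^3$, with the product metric $g_\cC$, and put $i_\pm=(\pm\pi,\mathrm{NP})$ and $i_0=(0,\mathrm{SP})$, where NP and SP are the poles. The Penrose map identifies $\R^{1+3}$ with $\hat N=I^+(i_-)\cap I^-(i_+)$ in such a way that
\[
g_\cC=\omega^2\eta,\qquad \omega=2\big(1+(t+|y|)^2\big)^{-1/2}\big(1+(t-|y|)^2\big)^{-1/2}.
\]
The boundary of $\hat N$ consists of $i_\pm$, $i_0$ and the light-like infinities $\cI^\pm$. The points of $\cI^+$ are labelled by the retarded time $t-|y|$ and the direction $y/|y|$. A tensor on $\R^{1+3}$ is of Schwartz class exactly when its extension by zero is smooth on $\cC$. We put
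\[
N^\pm=J^\pm(i_0)\setminus J^\pm(i_\pm),\qquad \Omega_\pm=\operatorname{int}N^\pm=N^\pm\setminus(\cI^\pm\cup\{i_0\}).
\]

\begin{definition}
A globally hyperbolic manifold $(M,g_M)$ has an \emph{asymptotically Minkowskian infinity} if an open set $E\subset M$ is identified with $\hat V\cap\hat N$, where $\hat V\subset\cC$ is a neighborhood of $\cI^-\cup\{i_0\}\cup\cI^+$, and $\omega^2g_M$ extends by $g_\cC$ to a smooth metric on $\hat V$.
\end{definition}

Extend $\omega$ to a positive smooth function on $M$, and glue $N^\pm$ to $(M,\omega^2g_M)$. This gives the \emph{extended space-time} $(\cM,g)$, in which $J^\pm(i_0)=N^\pm$. It is globally hyperbolic, because adding $i_0$ to a Cauchy surface of $M$ gives a Cauchy surface of $\cM$ \cite[Lemma 1]{AILT}. Let
\[
\cD=I^+(\Omega_-)\cap I^-(\Omega_+),\qquad D=\cD\cap M .
\]
Then $\cD=D\cup N^+\cup N^-$, and $D$ is the \emph{domain of outer communications}.

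Consider the equation
\begin{equation}\label{eq:phys}
\square_{g_M}u+F(x,u)=0,\qquad F\in C^\infty(M\times\R;\R),\quad F(x,0)=0.
\end{equation}
We call $F$ \emph{admissible} if $\omega^{-3}F(x,\omega z)$ extends by zero to a smooth function on $\cM\times\R$. An example is $F=du+au^\kappa$, with $d$ and $a$ of Schwartz class in $E$. Let $R_g$ denote scalar curvature. The conformal covariance of $\square_g-R_g/6$ shows that $u/\omega$ solves the equation with metric $g$ and non-linearity
\[
\cF(x,z)=\omega^{-3}F(x,\omega z)+\tfrac16(\omega^{-2}R_{g_M}-R_g)z .
\]
This function extends smoothly by $\cF=-z$ on $N^\pm$. For $f\in C_0^\infty(\Omega_-)$, let $u_f$ be the solution of
\begin{equation}\label{eq:ext}
\square_gu_f+\cF(x,u_f)=f,\qquad \supp u_f\subset J^+(\supp f).
\end{equation}
Given a compact set $K\subset\Omega_-$ and a point $p\in\Omega_+$, the solution exists on $I^-(p)$ for small $f\in C_0^\infty(K)$. It is unique and smooth, and it depends smoothly on $f$; see \cite[Ch.~9]{Ringstrom} and \cite[Lemma 2]{AILT}. Its incoming radiation field $h_f=u_f|_{\cI^-}$ does not depend on $(M,g_M,F)$.

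\begin{definition}\label{def:S}
The \emph{scattering functionals} are the maps $S_q(h_f)=u_f(q)$, $q\in\cI^+$. Those of two equations \emph{agree} if, for all compact sets $K\subset\Omega_-$ and $Y\subset\cI^+\cup\{i_0\}$, they have the same values for $q\in Y\cap\cI^+$ and all $f$ in a neighborhood of zero in $C_0^\infty(K)$.
\end{definition}

By Huygens' principle, $h_f$ is the radiation field of a free wave with compactly supported Cauchy data. So these functionals are restrictions of those of \cite{AILT}. For $F=du+au^\kappa$ the function $s\mapsto u_{sf}(q)$ is analytic, and it then makes no difference if the neighborhood is allowed to depend on $q$.

\begin{definition}\label{def:reg}
Equation \eqref{eq:phys} has a \emph{regular past time-like infinity} if there is $T_0>0$ with the following properties. The set $E$ contains $\{t-|y|\le-T_0\}$, the quantities $g_M-\eta$ and $\p_uF(\cdot,0)$ are of Schwartz class on that set, and the planes $\{t=-T\}$, $T\ge T_0$, are Cauchy surfaces of $M$.
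\end{definition}

This puts no condition on the late development of $M$, where black holes may form.

\subsection{Main result}

\begin{theorem}\label{thm:main}
Let $(M_j,g_{M_j})$, $j=1,2$, have asymptotically Minkowskian infinities, and let $F_j$ be admissible. Assume that the scattering functionals agree and that one of the following holds:
\begin{itemize}
\item[(a)] $D_j\times\{0\}\subset\supp\p_u^2F_j$ for $j=1,2$;
\item[(b)] both equations have a regular past time-like infinity.
\end{itemize}
Then there are a function $\gamma\in C^\infty(D_1)$ and a diffeomorphism $\Psi:\cD_1\to\cD_2$, equal to the identity on $N^\pm$, such that
\begin{equation}\label{eq:gauge}
\begin{split}
g_{M_1}&=e^{2\gamma}\Psi^*g_{M_2},\\
F_1(x,u)+\tfrac16R_{g_{M_1}}u&=e^{-3\gamma}F_2(\Psi(x),e^\gamma u)+\tfrac16e^{-2\gamma}(\Psi^*R_{g_{M_2}})u
\end{split}
\end{equation}
on $D_1$ and on a neighborhood of $D_1\times\{0\}$, respectively.

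Conversely, if such $\Psi$ and $\gamma$ exist and \eqref{eq:gauge} holds for all $u$, then the scattering functionals agree.
\end{theorem}

\begin{remark}
Let $F_j=d_ju+a_ju^\kappa$, with any integer $\kappa\ge2$. Then (a) says that $\{a_j\ne0\}$ is dense in $D_j$, and the second line of \eqref{eq:gauge} reads
\[
a_1=e^{(\kappa-3)\gamma}\Psi^*a_2,\qquad d_1+\tfrac16R_{g_{M_1}}=e^{-2\gamma}\Psi^*\big(d_2+\tfrac16R_{g_{M_2}}\big).
\]
So under (a) or (b) the theorem says exactly when the data agree. Condition (a) also covers functions such as $a(x)e^{-1/u^2}$, whose Taylor series at $u=0$ vanishes. We do not assume visibility. The condition $J^\pm(E)=M$ of \cite{AILT} gives $D=M$ when $E\subset D$, and by the converse the data carry no information about the coefficients outside $D$.
\end{remark}

\begin{remark}
As in \cite{AILT}, the dimension is $1+3$ and the extended metric is smooth at $i_0$, which excludes positive mass. The next theorem shows that the alternative ``(a) or (b)'' cannot be dropped. We do not characterize the space-times outside (b) on which the linear problem has a unique solution.
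\end{remark}

\subsection{An example of non-uniqueness}

The counterexamples to the Lorentzian Calder\'on problem in \cite{OS} use regions that do not communicate with the observer. In the following example every point does.

\begin{theorem}\label{thm:ex}
On $M=\R\times(\R^3\#\mathbb T^3)$ there are two globally hyperbolic metrics $g_1,g_2$ with the following properties. They are independent of $t$, equal $\eta$ outside a spatially compact set, and satisfy $D=M$. The scattering functionals of $\square_{g_j}u+F(x,u)=0$ agree for $F=0$, and for every admissible $F$ that vanishes on a certain slab $\R\times[-1,1]\times\mathbb T^2$. There is no conformal diffeomorphism from $(M,g_1)$ to $(M,g_2)$.
\end{theorem}

\begin{proof}
Embed a collar $(-2,2)\times\mathbb T^2$, with coordinates $(y_1,y_2,y_3)$, in $\R^3\#\mathbb T^3$ so that it does not separate. Take a Riemannian metric $h$ that equals $dy^2$ on the collar and outside a compact set. Let $\nu\in C_0^\infty(-2,2)$ equal $1$ on $[-1,1]$ and satisfy $0\le\nu<1$ elsewhere. Let $q\in C_0^\infty(-1,1)$ satisfy $q\ge0$, $q\not\equiv0$ and $|q'|<1$. Put $m_1=1$ and $m_2=(1+q'(y_1))^{-1/2}$, and define
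\[
g_j=-dt^2+(dy_1-\nu(y_1)dt)^2+m_j^2dy_2^2+dy_3^2
\]
over the collar, and $g_j=-dt^2+h$ elsewhere. Then $t$ is a time function and the speed of light is bounded, so $g_j$ is globally hyperbolic. Outside the slab $|y_1|\le1$, the field $\p_t$ is time-like, and the complement of the slab is connected. The time-like field $\p_t+\nu\p_1$ carries each point of the slab out of it, both to the future and to the past. Hence $D=M$.

In the slab,
\[
\square_{g_1}=-\p_t^2-2\p_t\p_1+\p_2^2+\p_3^2,\qquad m_2^{1/2}\square_{g_2}m_2^{-1/2}=\square_{g_1}+q'\p_2^2 .
\]
On functions that vanish for early $t$, define $\mathcal A=\exp(\frac12q(y_1)\p_2^2\p_t^{-1})$. After a Fourier series expansion in $y_2$ and a Laplace transform in $t$, this is multiplication by $\exp(-qk^2/2\zeta)$. The multiplier is holomorphic and bounded by $1$ for $\operatorname{Re}\zeta>0$, and its $y_1$-derivatives grow polynomially in $k$ for $\operatorname{Re}\zeta\ge1$. So $\mathcal A$ is causal in $t$ and preserves smoothness. It is the identity where $q=0$, and
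\[
(\square_{g_1}+q'\p_2^2)\mathcal A=\mathcal A\,\square_{g_1}.
\]
Let $u$ solve the scattering problem for $g_1$. For small data it exists up to any prescribed time. Replacing $u$ in the slab by $m_2^{-1/2}\mathcal Au$ gives a solution for $g_2$ with the same radiation fields. So the scattering functionals agree.

Finally, $g_1$ is flat in the slab and locally static outside it. Its Weyl tensor $W$ is therefore purely electric, and $W_{abcd}W^{abcd}=0$ only where $W=0$. In the slab, $g_2=-2dy_1\,d(t-y_1/2)+m_2^2dy_2^2+dy_3^2$ is a plane wave. It has $W_{abcd}W^{abcd}=0$, and $W\neq0$ where $m_2''\ne0$. The existence of such a point is a conformal invariant.
\end{proof}

\subsection{Structure of the proofs}

Both cases of Theorem \ref{thm:main} use the rays from a point that reach $\Omega_+$ before their cut points, in the spirit of the earliest light observations of \cite{KLU}.

In case (a), three Gaussian beams and one receiver detect whether given rays meet. This is the three-to-one relation of \cite{FLO}. We linearize at small non-zero solutions, an idea also found in \cite{LLPT}, and we identify a point as the first meeting point of two incoming rays. The potential is read from the second term of the asymptotics, as in \cite{FO}. See \cite{HUZ} for the use of beams with quadratic terms.

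In case (b), the basic estimate is Lemma \ref{lem:comp}. It is a local version, in wave coordinates, of the argument of Oksanen, Rakesh and Salo \cite{ORS2}, and the way it closes is due to them. Two ideas are added. First, near any point of $D$, the waves that correspond to the earliest arrivals have a single smooth front. These waves may have caustics in the past of the point, but this is harmless once that past is known. So the space-time can be recovered point by point in the causal order. Second, the recovery has to start at $t=-\infty$, where caustics cannot be avoided. Fronts at distance $T$ from the origin remain smooth for a time longer than any power of $T$, and this gain beats the H\"older loss that the caustics cause.

\section{Geometric properties and notations}

We write $\le$, $<$ and $\ll$ for the causal relations of $\cM$, and $\overline M=\cM\setminus(\Omega_+\cup\Omega_-)$. We use the following facts from \cite{BEE}. The relation $\le$ is closed and $\ll$ is open. The set $J^+(K)\cap J^-(K')$ is compact when $K$ and $K'$ are, and inextendible causal curves leave every compact set. The end points of a broken null geodesic are chronologically related. The cut function of null geodesics is lower semi-continuous, and before the cut point there is no conjugate point and no second causal geodesic.

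\subsection{Optimal rays}

A \emph{ray} is an inextendible null geodesic, up to parametrization. It is \emph{incoming} if it meets $\Omega_-$ and \emph{outgoing} if it meets $\Omega_+$. An incoming ray crosses $\cI^-$ transversally and never returns to $N^-$. We identify incoming rays of $\cM_1$ and $\cM_2$ that have the same part in $\Omega_-$, and likewise for outgoing rays and $\Omega_+$. Put
\[
A(x)=J^+(x)\cap\Omega_+,\qquad B(x)=J^-(x)\cap\Omega_- .
\]
Let $\p A(x)$ be the boundary of $A(x)$ in $\Omega_+$. A ray is \emph{optimal at $x$} if it contains a non-trivial segment of $\p A(x)$. \emph{Past-optimal} rays are defined in the same way from $B(x)$. All statements below have time-reversed versions.

\begin{lemma}\label{lem:opt}
Let $x\in\cD\setminus N^-$.
\begin{itemize}
\item[(i)] The optimal rays pass through $x$ and cover $\p A(x)$. Their directions at $x$ form a non-empty open set. Every point of $A(x)$ is in the causal future of a point of $\p A(x)$.
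\item[(ii)] An optimal ray meets no other ray through $x$ at a point $z\in\overline M$ with $z>x$.
\item[(iii)] The map $A$ is injective on $\cD\setminus N^-$.
\end{itemize}
Moreover, if $x_k\to x$ in $\cM_1$, $z_k\to z$ in $\cM_2$ and $A_1(x_k)=A_2(z_k)$, then $A_1(x)=A_2(z)$.
\end{lemma}

\begin{proof}
Let $p<p'$ lie on a null segment in $\p A(x)$, with $p\ne x$. The null geodesic from $x$ to $p$, followed by the segment, is unbroken because $p'\notin I^+(x)$. So optimal rays pass through $x$. Since $i_0\notin J^+(x)$, a time-like curve from $i_0$ to a point of $A(x)$ meets $\p A(x)$. The last part of a null geodesic from $x$ to a point of $\p A(x)$ lies in $\p A(x)$. A direction is optimal exactly when its geodesic reaches $\Omega_+$ before the cut point, and this is an open condition. This proves (i).

If two rays through $x$ meet at $z>x$, then their points after $z$ lie in $I^+(x)$. This gives (ii). If $A(x)=A(x')$, then two optimal rays pass through both points. If, say, $x<x'$, the same remark with $z=x'$ contradicts optimality at $x'$. This gives (iii).

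Finally, let $p\in\Omega_+$ with $x\ll p$. Then $p\in A_1(x_k)=A_2(z_k)$ for large $k$, so $z\le p$. Taking closures gives $A_1(x)\subset A_2(z)$, and the reverse inclusion is symmetric.
\end{proof}

\subsection{Observation time functions}\label{sec:obs}

We call a pair of compact sets $(K,K')$ \emph{free of caustics} if, for $p\in K'$ and $x\in J^+(K)\cap J^-(p)$, there is exactly one causal geodesic from $x$ to $p$, and its end points are not conjugate. By the compactness of causal geodesics and the inverse function theorem, this property survives a small enlargement of the sets. In $\cC$ it also survives a small perturbation of the metric. The square $\Gamma(x,p)$ of the proper time along the geodesic extends smoothly to a neighborhood of these pairs $(x,p)$.

Let $p_0>x_0$ be an interior point of a null segment in $\p A(x_0)$. Then $J^+(x_0)\cap J^-(p_0)$ is a piece of the corresponding optimal ray, and $(\{x_0\},\{p_0\})$ is free of caustics. Let $\mu$ be a short time-like curve with $\mu(0)=p_0$. Near $x_0$, the function
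\begin{equation}\label{eq:phi}
\varphi(x)=\inf\{s:\mu(s)\in A(x)\}
\end{equation}
solves $\Gamma(x,\mu(\varphi(x)))=0$ and is therefore smooth. Its gradient is null and non-zero, and at $x_0$ it is tangent to the optimal ray.

\begin{lemma}\label{lem:conf}
Let $\Psi:D_1\to D_2$ be a bijection with $A_2\circ\Psi=A_1$ and $B_2\circ\Psi=B_1$. Its extension by the identity on $N^\pm$ is a conformal diffeomorphism $\cD_1\to\cD_2$.
\end{lemma}

\begin{proof}
The extension also preserves $A$ and $B$. The sets $N^-$ and $N^+$ are characterized by $A=\Omega_+$ and $B=\Omega_-$, so by Lemma \ref{lem:opt} the pair $(A(x),B(x))$ determines $x\in\cD$. Let $x_k\to x$, and choose $p_\pm\in\Omega_\pm$ with $p_-\ll x\ll p_+$. Then $\Psi(x_k)$ eventually lies in the compact set $J^+(p_-)\cap J^-(p_+)$, and its only limit point is $\Psi(x)$ by Lemma \ref{lem:opt}. So $\Psi$ is continuous, and so is $\Psi^{-1}$.

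Let $x\notin N^-$. Four optimal rays with independent directions at $\Psi(x)$ give four functions \eqref{eq:phi} that are coordinates at $\Psi(x)$. Their pull-backs by $\Psi$ are the corresponding smooth functions on $\cM_1$. Thus $\Psi$ is smooth at $x$, and by symmetry it is a local diffeomorphism. It pulls an open piece of the null cone back to null covectors, so it is conformal. Reversing time, we see that $\Psi$ is a conformal diffeomorphism off $i_0$.

It follows that $\Psi$ preserves $\ll$ in both directions. A bijection of globally hyperbolic four-manifolds with this property is a smooth conformal diffeomorphism, by the theorem of Hawking, King, McCarthy and Malament \cite{HKM,Malament}.
\end{proof}

\section{Scattering functionals and linear waves in the extended space-time}

\subsection{The source-to-solution operator}

Suppose that the scattering functionals agree. Then, for small $f$,
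\begin{equation}\label{eq:sts}
u_f^{(1)}=u_f^{(2)}\quad\text{on }N^+\cap I^-(p).
\end{equation}
Indeed, the difference is a smooth solution of $(\square_{g_\cC}-1)w=0$ there and vanishes on the light cone of $i_0$, so it is zero by the energy estimate. This is the reduction of \cite[Theorem 3]{AILT}.

Let $V=\p_z\cF(\cdot,0)$ and $P=\square_g+V$. Let $G^\pm$ be the retarded and advanced inverses of $P$, and let $G(p,x)$ be the kernel of $G^+$. For $\phi\in C_0^\infty(\Omega_+)$ put $v^\phi=G^-\phi$. Differentiating \eqref{eq:sts} at $f=0$ and transposing, we get
\begin{equation}\label{eq:lin}
v_1^\phi=v_2^\phi\quad\text{on }\Omega_- .
\end{equation}

\subsection{Waves with a single front}

We write $H$ for the Heaviside function.

\begin{lemma}\label{lem:front}
Let $O$ be a relatively compact open set. Let $\mu:[s_0,s_1]\to N^+\setminus\overline O$ be a future-directed causal curve such that $(\overline O,\mu)$ is free of caustics. Assume that, for $x\in\overline O$, the first point of $\mu$ in $J^+(x)$ is $\mu(\varphi(x))$ with $s_0<\varphi(x)<s_1$, and that the ray from $x$ to this point is not tangent to $\mu$. Then
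\[
v_s(x):=\int_{s_0}^sG(\mu(s'),x)\,ds'=U(x,s)H(s-\varphi(x)),\qquad x\in O,
\]
where $U$ is smooth for $s\ge\varphi(x)$ and non-zero for $s=\varphi(x)$.

Suppose that the manifold is $\cC$ and that $P$ is perturbed slightly in $C^\infty$, with $\mu$ remaining causal. Then $\varphi$ changes in $C^3$ by at most a constant times some $C^m$ norm of the perturbation, $U$ stays bounded in $C^3$, and $U|_{s=\varphi}$ stays bounded away from zero.
\end{lemma}

\begin{proof}
Hadamard's construction \cite[Ch.~4]{Friedlander} with vertex $p$ applies on $J^+(\overline O)\cap J^-(p)$, since its coefficients are obtained by integrating along the geodesics from $p$. It gives
\begin{equation}\label{eq:had}
G(p,x)=\alpha\,\delta(\Gamma)+\sum_{k=0}^m\alpha_k\Gamma^kH(\Gamma)+r_m,\qquad\alpha\neq0,
\end{equation}
with smooth coefficients $\alpha,\alpha_k$. The remainder $r_m$ is the advanced solution whose source is the error of the truncated series. It vanishes outside $J^-(p)$, and by energy estimates it has as many derivatives in $(p,x)$ as we wish when $m$ is large. Non-tangency gives $\p_s\Gamma(x,\mu(s))\ne0$ at $s=\varphi(x)$. Integrating \eqref{eq:had} along $\mu$ now proves the first claim. The second follows because the construction uses only geodesic and transport equations and energy estimates on a fixed compact set.
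\end{proof}

\begin{lemma}\label{lem:jets}
Let $x\in D$. Then $A(x)$ is the causal future, in $\Omega_+$, of the support of the distribution $\phi\mapsto v^\phi(x)$. The map $\phi\mapsto(v^\phi(x),dv^\phi(x))$ is onto $\R\times T_x^*M$.
\end{lemma}

\begin{proof}
The distribution is $G(\cdot,x)|_{\Omega_+}$, and it is supported in $A(x)$. Formula \eqref{eq:had} holds near the interior points of the null segments in $\p A(x)$. So the support contains $\p A(x)$, and Lemma \ref{lem:opt}(i) gives the first claim.

Suppose that $cv^\phi(x)+Xv^\phi(x)=0$ for all $\phi$, where $c\in\R$ and $X\in T_xM$. The coefficient of $\delta'(\Gamma)$ shows that $X$ is orthogonal to all optimal directions, so $X=0$. The coefficient of $\delta(\Gamma)$ then gives $c=0$.
\end{proof}

\subsection{A local comparison of two operators}

Let $O$ be an open subset of $\{|x|<5\}\subset\R^{1+3}$. On $O$, consider $\hat P_j=\hat g_j^{ab}\p_a\p_b$, $j=1,2$, where $\hat g_j^{00}=-1$ and $|\hat g_j^{ab}-\eta^{ab}|\le10^{-2}$. Let $K=J^-(x_*)\cap\{t\ge t_0\}$, with the causal past taken for $\hat g_1$, be a compact subset of $O$. Put $K_0=K\cap\{t=t_0\}$.

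For $k=1,\dots,9$, let $U_{jk}(x,s)H(s-\varphi_{jk}(x))$ solve $\hat P_ju=0$ in $O$, for $s$ in an interval containing $\varphi_{1k}(K)$. Here $\hat g_j(d\varphi_{jk},d\varphi_{jk})=0$, and $U_{jk}$ is smooth for $s\ge\varphi_{jk}$. We assume the following, for some constant $\Lambda$.
\begin{itemize}
\item[(C1)] The $C^3$ norms of $\hat g_j$, $\varphi_{jk}$ and $U_{jk}$ are at most $\Lambda$. Also $\p_t\varphi_{jk}\ge1/\Lambda$, and $|U_{jk}|\ge1/\Lambda$ at $s=\varphi_{jk}$.
\item[(C2)] On $K$, every symmetric tensor $Q$ with $Q^{00}=0$ satisfies the bound $|Q|\le\Lambda\sum_k|Q(d\varphi_{1k},d\varphi_{1k})|$.
\item[(C3)] For $x=(t,y)\in K$ there is a point $\Theta_kx=(\tilde t,y)$ with $\varphi_{2k}(\Theta_kx)=\varphi_{1k}(x)$, and the segment from $x$ to $\Theta_kx$ lies in $O$.
\end{itemize}
A quadratic form that vanishes on an open piece of the null cone is a multiple of the metric. Hence any open set of null directions contains nine for which (C2) holds at a given point. Put
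\[
\psi_k=\varphi_{1k}-\varphi_{2k},\qquad w_k(x,s)=U_{1k}(x,s)-U_{2k}(\Theta_kx,s).
\]

\begin{lemma}\label{lem:comp}
Assume that $|\psi_k|+|d\psi_k|+|w_k|+|d_xw_k|\le\delta$ for all $k$, all $x\in K_0$ and all $s\in[\varphi_{1k}(x),\varphi_{1k}(x_*)]$. Then $\|\hat g_1-\hat g_2\|_{L^2(K)}\le C\delta$, where $C$ depends only on $\Lambda$.
\end{lemma}

\begin{proof}
Put $\zeta_{jk}=\hat P_j\varphi_{jk}$ and
\[
Y_0=\sum_k(|\psi_k|+|d\psi_k|),\qquad Y=Y_0+\sum_k|\zeta_{1k}-\zeta_{2k}| .
\]
The eikonal equations give
\[
(\hat g_1-\hat g_2)(d\varphi_{1k},d\varphi_{1k})=-\hat g_2(d\psi_k,d\varphi_{1k}+d\varphi_{2k}).
\]
So $|\hat g_1-\hat g_2|\le CY_0$ by (C2). From now on we drop the index $k$. We have
\begin{equation}\label{eq:c1}
|\hat P_1\psi|=|\zeta_1-\zeta_2-(\hat P_1-\hat P_2)\varphi_2|\le CY .
\end{equation}

Write $\hat P_j$ in the coordinates $z_j=(\varphi_j,y)$, in which $\Theta$ is the identity. The second order coefficients are $\hat g_j(dz_j^a,dz_j^b)$, and the only first order coefficient is $\zeta_j$. We also have $|\Theta x-x|\le\Lambda|\psi(x)|$. Hence the second order coefficients of $\hat P_1$ at $x$ and of $\hat P_2$ at $\Theta x$ differ by $O(Y_0(x))$, and the first order coefficients differ by $O(Y(x))$. Since $\hat P_jU_j=0$ for $\varphi_j\le s$,
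\begin{equation}\label{eq:c2}
|\hat P_1w|\le CY\quad\text{on }K\cap\{\varphi_1\le s\}.
\end{equation}

Let $c_j(x)=U_j(x,\varphi_j(x))$ and $L_j=\hat g_j^{ab}(\p_a\varphi_j)\p_b$. The coefficient of $\delta(s-\varphi_j)$ in the wave equation gives $\zeta_j=-2L_jc_j/c_j$. Put $c=c_1-c_2\circ\Theta$, so that $c(x)=w(x,\varphi_1(x))$. Subtracting the two formulas in the coordinates $z_j$, we get
\begin{equation}\label{eq:c3}
|\zeta_1-\zeta_2|\le C(|L_1c|+|c|+Y_0).
\end{equation}

Let $\|\cdot\|$ be the norm of $L^2(K,e^{-2\sigma t}dx)$. Lemma \ref{lem:energy} and \eqref{eq:c1} give
\[
\|Y_0\|\le C\sigma^{-1}\|Y\|+C_\sigma\delta .
\]
On $\{\varphi_1=s\}$ we have $w=c$ and $L_1w=L_1c$, because $L_1$ is tangent to this surface. Apply Lemma \ref{lem:energy} to $w$, use \eqref{eq:c2}, and integrate over $s\in\varphi_1(K)$. This gives
\[
\|L_1c\|+\|c\|\le C\sigma^{-1/2}\|Y\|+C_\sigma\delta .
\]
With \eqref{eq:c3} we obtain $\|Y\|\le C\sigma^{-1/2}\|Y\|+C_\sigma\delta$. It remains to fix a large $\sigma$.
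\end{proof}

\section{Microlocal analysis of the non-linear interaction}

Fix $p\in\Omega_+$ and a small source $f_0$, which we call the background. On $I^-(p)$ put $b_k(x)=\p_z^k\cF(x,u_{f_0}(x))$. In this section $P=\square_g+b_1$, and $G^\pm$ are the inverses of this operator. Note that $b_2$ and $b_3$ are supported in $\overline M$.

Let $f_1,f_2,f_3\in C_0^\infty(\Omega_-)$ and $f_4\in C_0^\infty(\Omega_+\cap I^-(p))$. Put $u_l=G^+f_l$ for $l\le3$, and $u_4=G^-f_4$. Differentiating \eqref{eq:ext} three times gives
\begin{equation}\label{eq:T}
\begin{split}
\cT&:=-\int f_4\,\p_{\e_1}\p_{\e_2}\p_{\e_3}u_{f_0+\e_1f_1+\e_2f_2+\e_3f_3}\big|_{\e=0}\,dV_g\\
&=\int u_4\Big(b_3u_1u_2u_3-\sum_{\rm cyclic}b_2u_1G^+(b_2u_2u_3)\Big)dV_g .
\end{split}
\end{equation}
By \eqref{eq:sts}, the data determine $\cT$. We extend $\cT$ to complex $f_l$ by multilinearity.

\subsection{Gaussian beams}

Let $\gamma_1,\gamma_2,\gamma_3$ be distinct incoming rays, and let $\gamma_4$ be a ray that meets $\Omega_+\cap I^-(p)$. Give each an affine parameter, future or past directed, and put $\xi_l=\dot\gamma_l^\flat$. Along any compact segment of $\gamma_l$ there is a Gaussian beam
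\[
\mathcal U_l=e^{i\Phi_l/h}(c_{l0}+hc_{l1}+\cdots),\qquad P\,\mathcal U_l=O(h^\infty),
\]
see \cite{FO,Ralston}. On $\gamma_l$ we have $\Phi_l=0$, $d\Phi_l=\xi_l$ and $c_{l0}\ne0$, and near it $\operatorname{Im}\Phi_l\ge c\operatorname{dist}(\cdot,\gamma_l)^2$. All error bounds hold with all derivatives on compact sets.

The eikonal and transport equations are solved to infinite order on $\gamma_l$, starting from one point. We choose this point in $\Omega_-$ for $l\le3$ and in $\Omega_+\cap I^-(p)$ for $l=4$. The functions $\Phi_l$ and $c_{l0}$ do not depend on $b_1$. The next transport equation is
\[
2g(d\Phi_l,dc_{l1})+(\square_g\Phi_l)c_{l1}=iPc_{l0}.
\]
So if $b_1$ is changed by $\Delta$, then $c_{l1}/c_{l0}$ changes at a point $q\in\gamma_l$ by $\frac i2I_l$, where
\[
I_l=\int\Delta(\gamma_l(s))\,ds
\]
is taken from the starting point to $q$.

We take $f_l=[P,\chi_l]\,\mathcal U_l$, where $\chi_l$ switches the beam on near its starting point. These sources can be chosen the same for the two equations. By energy estimates, $u_l=\chi_l\mathcal U_l+O(h^\infty)$ on the compact set that contributes to \eqref{eq:T}.

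\begin{lemma}\label{lem:int}
\textup{(i)} If the four rays have no common point in $\overline M$, then $\cT=O(h^\infty)$.

\textup{(ii)} Suppose that the four rays are distinct, that $q\in M$ is their only common point in $\overline M$, and that $\xi_1+\xi_2+\xi_3+\xi_4=0$ at $q$. Then
\[
\cT=ch^2\big(b_3(q)+\tau h+O(h^2)\big).
\]
If $b_3$ vanishes near $q$, then
\[
\cT=c'h^4\big(b_2(q)^2+\tau'h+O(h^2)\big).
\]
The constants $c$ and $c'$ are non-zero and independent of $\cF$.

\textup{(iii)} In the situation of \textup{(ii)}, consider two equations with the same metric, and let $\Delta=b_1^{(1)}-b_1^{(2)}$. If $b_3^{(1)}=b_3^{(2)}$ near $q$, the two numbers $\tau$ differ by $\frac i2b_3(q)\sum_lI_l$. If $b_3^{(j)}=0$ and $b_2^{(1)}=\pm b_2^{(2)}$ near $q$, the two numbers $\tau'$ differ by $\frac i2b_2(q)^2\sum_lI_l$.
\end{lemma}

\begin{proof}
Modulo $O(h^\infty)$, the product $b_2u_2u_3$ is a finite sum of terms $e^{i\Phi/h}b$ with $\Phi=\Phi_2+\Phi_3$. Each term is supported near a point of $\gamma_2\cap\gamma_3\cap\overline M$. At such a point $\sigma_1:=g(d\Phi,d\Phi)=2g(\xi_2,\xi_3)$ is non-zero, since $\xi_2$ and $\xi_3$ are not parallel. We have
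\[
P(e^{i\Phi/h}\tilde b)=e^{i\Phi/h}\big(-h^{-2}\sigma_1\tilde b+ih^{-1}(2g(d\Phi,d\tilde b)+\tilde b\,\square_g\Phi)+P\tilde b\big).
\]
So a recursion gives an amplitude $\tilde b=-h^2b/\sigma_1+\cdots$, supported in $\supp b$, with $P(e^{i\Phi/h}\tilde b)=e^{i\Phi/h}b+O(h^\infty)$. As its support is compact, $G^+(e^{i\Phi/h}b)=e^{i\Phi/h}\tilde b+O(h^\infty)$. The potential $b_1$ enters this recursion only at order $h^4$. Define $\sigma_2$ and $\sigma_3$ cyclically.

Thus the integrand of \eqref{eq:T} is $O(h^\infty)$ away from the common points of the four rays in $\overline M$, which proves (i). Near $q$ it is $e^{i\sum\Phi_l/h}$ times a power series in $h$. The cubic term of \eqref{eq:T} contributes a series that starts with $b_3\prod c_{l0}$. The quadratic terms contribute one that starts with $h^2b_2^2\sum\sigma_k^{-1}\prod c_{l0}$. At $q$ we have $\sigma_1+\sigma_2+\sigma_3=g(\xi_4,\xi_4)=0$, and therefore
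\[
\frac1{\sigma_1}+\frac1{\sigma_2}+\frac1{\sigma_3}=-\frac{\sigma_1^2+\sigma_2^2+\sigma_3^2}{2\sigma_1\sigma_2\sigma_3}\ne0 .
\]
The phase $\sum\Phi_l$ vanishes at $q$, is stationary there, and has a Hessian with positive definite imaginary part. Stationary phase \cite[Theorem 7.7.5]{Hormander} gives (ii).

Under the hypotheses of (iii), the two equations give the same leading amplitude near $q$. The next amplitudes differ only through the $c_{l1}$, and this difference enters $\tau$ or $\tau'$ through its value at $q$. This proves (iii).
\end{proof}

\subsection{Detection of intersections}

\begin{lemma}\label{lem:three}
Assume that the scattering functionals agree and that $F_1$ satisfies \textup{(a)}. Let $\alpha,\alpha'$ be incoming rays and $\beta$ an outgoing ray. Suppose that in $\cM_1$ they are distinct and have exactly one common point $q$ in $\overline{M_1}$, and that $q\in M_1$. Then in $\cM_2$ they have a common point in $\overline{M_2}$.
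\end{lemma}

\begin{proof}
Fix $p$ and a compact set of sources that serve for these rays and for all nearby ones. Call a point of $M_1$ \emph{good} if, for some background that is small in the sense of \eqref{eq:sts}, either $b_3\ne0$ at the point, or $b_3$ vanishes near it and $b_2\ne0$ at it.

Suppose first that $q$ is good. The three directions at $q$ span a three-dimensional Lorentzian space, whose null directions form a circle. Choose a fourth direction on this circle close to that of $\alpha$, so that its ray is incoming. Any three of the four directions are independent. So the four rays can be parametrized in such a way that $\sum\xi_l=0$. By Lemma \ref{lem:int}(ii), $\cT$ is not $O(h^\infty)$, and Lemma \ref{lem:int}(i) in $\cM_2$ gives the claim.

Next we show that $q$ is a limit of good points. By the time-reversed Lemma \ref{lem:jets}, there is $f_*$ with $\p_su_{sf_*}(q)\neq0$ at $s=0$. Hence the map $(x,s)\mapsto(x,u_{sf_*}(x))$ is a local diffeomorphism at $(q,0)$. By (a), there are $(x,s)$ arbitrarily close to $(q,0)$ such that $b_2(x)\ne0$ for the background $sf_*$. Either $x$ is good, or it is a limit of points where $b_3\neq0$.

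Take good points $q_n\to q$ and rays through them that converge to $\alpha,\alpha',\beta$. Any common points of the perturbed rays in $\overline{M_1}$ stay in a compact set, and so converge to $q$. In a small causally convex neighborhood of $q$, two distinct rays meet at most once. So $q_n$ is the only common point for large $n$. The perturbed rays therefore meet in $\overline{M_2}$, again within a fixed compact set, and we pass to the limit.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The converse holds because the gauge transformation maps solutions of \eqref{eq:ext} in $\cD_2$ to solutions in $\cD_1$ and is trivial on $N^\pm$. For the direct statement, Step 1 constructs $\Psi$ in case (a), and Steps 2--4 construct it in case (b). Step 5 determines $F$ in both cases.

\medskip
{\it {\bf Step 1:} The conformal class in case \textup{(a)}.}

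Let $q\in D_1$. Let $\alpha\ne\alpha'$ be incoming rays through $q$, with $\alpha$ past-optimal. By the time-reversed Lemma \ref{lem:opt}(ii), $q$ is their first common point in $\overline{M_1}$. Let $\beta\ne\alpha,\alpha'$ be optimal at $q$. Then $q$ is the only common point of the three rays in $\overline{M_1}$. By Lemma \ref{lem:three}, in $\cM_2$ the ray $\beta$ passes through a point of $\alpha\cap\alpha'\cap\overline{M_2}$.

Let $\tilde q$ be the first point of this set. It is not on $\cI^-$, since $\alpha$ and $\alpha'$ do not meet there. If it were on $\cI^+$, it would be the only point of the set, and all the rays $\beta$ would pass through it. They would then do so in $\cM_1$ as well, contrary to Lemma \ref{lem:opt}(ii). So $\tilde q\in D_2$.

For each such $\beta$ we have $\beta\cap\Omega_+\subset A_2(\tilde q)$. The at most two excluded optimal rays are limits of the others, so $\p A_1(q)\subset A_2(\tilde q)$. By Lemma \ref{lem:opt}(i), $A_1(q)\subset A_2(\tilde q)$.

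Conversely, let $\beta\neq\alpha,\alpha'$ be optimal at $\tilde q$ in $\cM_2$. The three rays have no common point in $\overline{M_2}$ before $\tilde q$, by the choice of $\tilde q$, and none after it, by optimality. By Lemma \ref{lem:three} with the indices exchanged, they meet in $\overline{M_1}$, necessarily at or after $q$. As above, $A_2(\tilde q)\subset A_1(q)$.

Thus $A_2(\tilde q)=A_1(q)$. By Lemma \ref{lem:opt}(iii), the point $\Psi(q):=\tilde q$ does not depend on $\alpha$ and $\alpha'$. By symmetry, $\Psi:D_1\to D_2$ is a bijection. Any incoming ray through $q$ can serve as $\alpha'$, so it passes through $\Psi(q)$. Hence $B_1(q)\subset B_2(\Psi(q))$, and equality holds by symmetry. By Lemma \ref{lem:conf}, $\Psi$ extends to a conformal diffeomorphism $\cD_1\to\cD_2$.

\medskip
{\it {\bf Step 2:} Wave coordinates near past infinity in case \textup{(b)}.}

Enlarge $\cM_j$ by adding the rest of $\cC\setminus I^+(i_-)$. By Definition \ref{def:reg}, the operator $P_j$ extends smoothly. Every inextendible time-like curve meets $\{t=-T_0\}\cup\{i_0\}$, and below this set the manifold is a part of the cylinder. It follows that the time slice $\Sigma$ of $\cC$ through $i_-$ is a Cauchy surface. Since $\Sigma\setminus\{i_-\}\subset\Omega_-$, the smooth functions $v_1^\phi$ and $v_2^\phi$ have the same Cauchy data on $\Sigma$ by \eqref{eq:lin}. Therefore
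\begin{equation}\label{eq:past}
v_1^\phi=v_2^\phi\quad\text{in the past of }\Sigma .
\end{equation}

Let $\mathcal P_j=\square_{g_{M_j}}+\p_uF_j(\cdot,0)$. The functions $\mathcal P_j1$ and $\mathcal P_jx^a$, cut off to early times, are of Schwartz class. The retarded solutions with these sources, computed in the compactification, are smooth and vanish outside $J^+(i_-)$. They thus vanish to infinite order on $\{i_-\}\cup\cI^-\cup\{i_0\}$, which means that they are of Schwartz class in $\{t\le-T_0\}$. Hence, at early times, $\mathcal P_j$ annihilates functions $e_j$ and $X_j^a$ that differ from $1$ and $x^a$ by Schwartz functions.

For large negative $t$ we replace the metric by $e_j^2g_{M_j}$ and use the coordinates $X_j^a/e_j$. We cut these changes off so that they are trivial at later times. They are then Schwartz class perturbations of the identity, and they do not affect the data. After increasing $T_0$, we may thus assume that
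\[
\mathcal P_j=\square_{g_{M_j}}=g_{M_j}^{ab}\p_a\p_b\quad\text{for }t\le2-T_0 .
\]

\medskip
{\it {\bf Step 3:} The two metrics agree in the distant past.}

Put $\hat g_j^{ab}=g_{M_j}^{ab}/|g_{M_j}^{00}|$ and
\[
\cE(T)=\sup\{|\hat g_1-\hat g_2|(x):t\le-T_0,\ |x|\ge T\}.
\]
Then $\cE(T)=O(T^{-\infty})$. We claim that there is an absolute constant $\vartheta>0$ such that, for every $\ell\ge2$ and all large $T$,
\begin{equation}\label{eq:iter}
\cE(T)\le C_\ell\,\cE(T^\ell/2)^\vartheta .
\end{equation}
Given this, choose $\ell$ with $(\ell-1)\vartheta\ge4$. For large $T$ we have $\cE(T)\le\cE(T^{\ell-1})^{\vartheta/2}$ and $\cE(T)\le1/T$. Iterating $n$ times gives $\cE(T)\le T^{-2^n}$, and so $\cE(T)=0$.

\emph{Rescaling.} To prove \eqref{eq:iter}, fix $x_*=(t_*,y_*)$ with $t_*\le-T_0$ and $T=|x_*|$ large. Put $R=T^\ell$ and $\e=\cE(R/2)$. If $\e=0$, use instead any sufficiently small $\e>0$. After a rotation, $y_*=(|y_*|,0,0)$. Fix once and for all nine unit vectors $\theta_k$, with first components at least $1/2$, such that the covectors $dt-\theta_k\cdot dy$ satisfy (C2). Then $t_*-\theta_k\cdot y_*\le-T/2$.

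Multiply $g_{M_j}-\eta$ and the potential by $\chi((t-\langle y\rangle)/T)$, where $\chi=1$ on $(-\infty,-1/5]$ and $\chi=0$ on $[-1/10,\infty)$. The resulting perturbations of Minkowski space are $O(T^{-\infty})$ in every Schwartz seminorm, and nothing has changed in
\[
\mathcal Q=\{t-|y|\le-T/4\}.
\]
Now pass to the coordinates $x'=(x-x_*)/R$ and compactify in these. This changes the compactification by a conformal automorphism of $\cC$, so \eqref{eq:lin} and \eqref{eq:past} remain true for the original operators. The cut-off operators become operators $P_j'$ on $\cC$ that equal $\square_{g_\cC}-1$ outside $\hat N$. Rescaling costs only powers of $R$, so they differ from $\square_{g_\cC}-1$ by $O(T^{-\infty})$ in every $C^m$ norm.

Let $\mu_k(s)$, $|s|\le10$, be the point of $\cI^+$ with direction $\theta_k$ and retarded time $s$ in the coordinates $x'$. For $g_\cC$, the ball $\{|x'|\le5\}$ and $\mu_k$ form a pair that is free of caustics. Indeed, for $x\in\hat N\cup\cI^+$ and $p\in\cI^+$, the time difference plus the distance on $\mathbb S^3$ is less than $2\pi$. Lemma \ref{lem:front} gives solutions $v_{jks}$ for $P_j'$. After multiplication by the Penrose factor, they have in this ball the form $U_{jk}H(s-\varphi_{jk})$, with uniform bounds (C1), and
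\[
\varphi_{jk}=t'-\theta_k\cdot y'+O(T^{-\infty})\quad\text{in }C^3 .
\]

\emph{A weak estimate.} Let $s\le2/R$. The original retarded time of $\mu_k(s)$ is at most $-T/2+2$. Along a future-directed causal curve of a cut-off metric, $t-|y|$ can decrease by at most $O(T^{-\infty})$. Hence the causal past of a small neighborhood of $\mu_k([-10,s])$ meets $\hat N$ only in the interior of $\mathcal Q$. For sources in this neighborhood, the cut-off has no effect on the advanced solutions. Approximating the source of $v_{jks}$ by functions $\phi\in C_0^\infty(\Omega_+)$, we see from \eqref{eq:past} that $v_{1ks}=v_{2ks}$ in the past of $\Sigma$.

Let $\hat P_j'$ be $P_j'$ divided by $|g_{M_j}^{00}|$, taken for the cut-off metric. On $\{t'\le-1/2\}$ we have $|x|\ge R/2$, and so $|\hat g_1-\hat g_2|\le\e$. On that set, all Schwartz seminorms of $\hat g_1-\hat g_2$ are $O(R^{-\infty})$. Interpolation shows that the coefficients of $\hat P_1'-\hat P_2'$ are $O(\e^{1/2})$ there in every $C^m$ norm of $\cC$. Away from $\mu_k$,
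\[
\hat P_1'(v_{1ks}-v_{2ks})=(\hat P_2'-\hat P_1')v_{2ks}.
\]
We pair this with the advanced solution of the transposed equation with source $f$. The $v_{2ks}$ are uniformly bounded distributions of a fixed order. So, for an absolute constant $m$,
\begin{equation}\label{eq:weak}
|\langle v_{1ks}-v_{2ks},f\rangle|\le C\e^{1/2}\|f\|_{C^m},\qquad f\in C_0^\infty(\{|x'|<5,\ t'<-1/2\}).
\end{equation}

\emph{A pointwise estimate.} Let $\rho=\e^{1/(2m+10)}$, which is $O(R^{-\infty})$. Consider points $x'$ of $J^-(0)\cap\{-2\le t'\le-1\}$, with the causal past taken for $\hat g_1$. At these points $\varphi_{jk}\le1/R$. Apply \eqref{eq:weak} to an approximate delta function of width $\rho$ at $x'$. For a suitable constant $C_0$, we get
\[
|v_{1ks}(x')-v_{2ks}(x')|\le C\rho\quad\text{if }s\le2/R\text{ and }\min_j|s-\varphi_{jk}(x')|\ge C_0\rho .
\]
For $s$ between $\varphi_{1k}(x')$ and $\varphi_{2k}(x')$, one of the two waves vanishes and the other is bounded away from zero. Hence $|\psi_k|\le2C_0\rho$, in the notation of Lemma \ref{lem:comp}. The same estimate and the Lipschitz bounds then give $|w_k|\le C\rho$ for $\varphi_{1k}(x')\le s\le1/R$. Taking difference quotients with step $\rho^{1/2}$ in past time-like directions, we obtain $|d\psi_k|+|d_{x'}w_k|\le C\rho^{1/2}$ on $t'=-1$.

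We now apply Lemma \ref{lem:comp} with $K=J^-(0)\cap\{t'\ge-1\}$, taking for $O$ the $R^{-1}$-neighborhood of $K$. This set lies in $\mathcal Q\cap\{t\le2-T_0\}$, so the operators have the required form on it. Condition (C3) holds because $\psi_k=O(T^{-\infty})$. We obtain $\|\hat g_1-\hat g_2\|_{L^2(K)}\le C\rho^{1/2}$. The coefficients are uniformly Lipschitz, and $K$ contains a fixed cone with vertex $x_*$, so $|\hat g_1-\hat g_2|(x_*)\le C\rho^{1/6}$. All constants are independent of $x_*$, and $\cE$ is non-increasing. This proves \eqref{eq:iter} with $\vartheta=1/(12m+60)$.

We conclude that $g_{M_1}$ and $g_{M_2}$ are conformal on some half-space $\{t<-T\}$. They have the same wave coordinates, so the conformal factor is constant, and it equals $1$ at infinity. Thus $P_1=P_2$ on $\{t<-T\}$. By \eqref{eq:past} and uniqueness for the Cauchy problem, $v_1^\phi=v_2^\phi$ there for all $\phi$.

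\medskip
{\it {\bf Step 4:} Continuation in the causal order in case \textup{(b)}.}

For large $T$, each point of $\{t<-T\}$ is joined to $\cI^+$ and to $\cI^-$ by time-like curves. Hence $D_j=M_j\cap I^-(\Omega_+)$, which is a past set in $M_j$. For $x\in D_1$ and $\tilde x\in D_2$, write $\tilde x=\Psi(x)$ if there is $\lambda(x)\ne0$ with
\[
v_1^\phi(x)=\lambda(x)v_2^\phi(\tilde x)\quad\text{for all }\phi\in C_0^\infty(\Omega_+).
\]
By Lemma \ref{lem:jets}, this implies $A_1(x)=A_2(\tilde x)$. So $\Psi$ is a well-defined injective map on a subset of $D_1$.

Let $Z\subset D_1$ be the open set of points near which the following hold. The map $\Psi$ is a conformal local diffeomorphism that preserves the time orientation, $\lambda$ is smooth, and the operator $w\mapsto P_1(\lambda\Psi^*w)$ is a multiple of $w\mapsto\Psi^*P_2w$. By Step 3, $Z$ contains $\{t<-T\}$.

Suppose that $x\in D_1\setminus Z$. The set $(J^-(x)\cap M_1)\setminus Z$ is compact. Let $x_0$ minimize a time function on it. Then every point of $M_1$ that precedes $x_0$ lies in $Z$.

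\emph{The image of $x_0$.} Let $x_n\to x_0$ with $x_n<x_0$. Fix $x_-\ll x_0$ in $M_1$ and $p\in A_1(x_0)$. Then $\Psi(x_-)\le\Psi(x_n)\le p$ for large $n$. So $\Psi(x_n)$ has limit points, and they lie in $\cD_2\setminus N^-$. By Lemma \ref{lem:opt} there is only one, $\tilde x_0$, and $A_2(\tilde x_0)=A_1(x_0)$. It is not in $N^+$, since otherwise the injectivity of $A_1$ would give $x_0=\tilde x_0\in N^+$. Hence $\tilde x_0\in D_2$.

\emph{Common coordinates.} Choose $\phi_*,\phi^0,\dots,\phi^3$ such that $v_j^{\phi_*}\ne0$ and the quotients $v_j^{\phi^a}/v_j^{\phi_*}$ are coordinates, both at $x_0$ for $j=1$ and at $\tilde x_0$ for $j=2$. This is possible because, by Lemma \ref{lem:jets}, each of the two requirements is the non-vanishing of a non-zero polynomial in the five functions. The points $x_0$ and $\tilde x_0$ have the same coordinates. Moreover, $\Psi$ is the identity in these coordinates on an open set $Z_0\subset Z$ that contains all points $x<x_0$ near $x_0$.

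The operator $w\mapsto P_j(v_j^{\phi_*}w)$ annihilates constants and coordinates. So it is a multiple of an operator $\hat P_j=\hat g_j^{ab}\p_a\p_b$. The two conformal classes agree on $Z_0$, and hence at $x_0$. After an affine change of coordinates and a normalization, $x_0=0$, $\hat g_j^{00}=-1$ and $\hat g_j(0)=\eta$.

\emph{Comparison.} Choose nine optimal rays at $x_0$ that satisfy (C2), and time-like curves $\mu_k$ as in Section \ref{sec:obs}. Since $A_2(\tilde x_0)=A_1(x_0)$, the same curves serve for $\tilde x_0$. Lemma \ref{lem:front} and division by $v_j^{\phi_*}$ give solutions $U_{jk}H(s-\varphi_{jk})$ of $\hat P_ju=0$ near $0$, with $\varphi_{jk}(0)=0$. By the definition of $\Psi$ and an approximation of the sources, these solutions agree on $Z_0$ for $j=1,2$. Conditions (C1)--(C3) hold near $0$.

Fix a small $\e>0$. The compact set $J^-(0)\cap\{t=-\e\}$ lies in $Z_0$. So for $x_*\gg0$ close to $0$, the bottom $K_0$ of $K=J^-(x_*)\cap\{t\ge-\e\}$ lies in $Z_0$. Lemma \ref{lem:comp} with $\delta=0$ gives $\hat g_1=\hat g_2$ on $K$. For each $\phi$, the two functions $v_j^\phi/v_j^{\phi_*}$ now solve the same equation in $K$ and agree near $K_0$. So they agree on $K$. Thus the interior of $K$ lies in $Z$. It contains $x_0$, which is a contradiction.

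Hence $Z=D_1$, and by symmetry $\Psi:D_1\to D_2$ is a conformal diffeomorphism. It preserves $A$. It is the identity on $\{t<-T\}$, and so near $\cI^-$, and therefore it also preserves $B$. By Lemma \ref{lem:conf}, it extends to a conformal diffeomorphism $\cD_1\to\cD_2$.

\medskip
{\it {\bf Step 5:} The potential and the non-linearity.}

In both cases we identify $\cD_1$ with $\cD_2$ by $\Psi$ and make a conformal change of the second equation. The conformal factor equals $1$ on $N^\pm$, so the data do not change. We may thus assume that both equations have the same metric $g$ on $\cD$. It remains to prove that $\cF_1=\cF_2$ near $D\times\{0\}$, which is \eqref{eq:gauge} in the compactified form. In case (b), Step 4 shows that $P_1\circ\lambda$ is a multiple of $P_2$. The first order terms give $d\lambda=0$, and so $V_1=V_2$.

Fix $x\in D$ and $f_*\in C_0^\infty(\Omega_-)$ such that $\p_su^{(1)}_{sf_*}(x)\neq0$ at $s=0$. Choose $x_+\in D$ and $p_\pm\in\Omega_\pm$ with $x\ll x_+\ll p_+$ and $\supp f_*\subset I^+(p_-)$. Let
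\[
W=D\cap I^+(p_-)\cap I^-(x_+).
\]
For $q\in W$, a time-like curve from $i_0$ to $p_+$ meets $\p A(q)$ before $p_+$. A fixed time-like curve from $p_-$ to $i_0$ meets $\p B(q)$ within its compact part that lies in $J^-(x_+)$. So we can use optimal and past-optimal rays at all $q\in W$, with receivers in $I^-(p_+)$ and sources in one compact set. In particular, the backgrounds $sf_*$, $|s|<s_0$, may be used with $s_0$ independent of $q$. Put $\Delta(q,s)=b_1^{(1)}(q)-b_1^{(2)}(q)$ for these backgrounds. We claim that, for $q\in W$,
\begin{equation}\label{eq:Delta}
\Delta(q,s)=0\quad\text{if }b_2^{(1)}(q)\ne0\text{ or }b_2^{(2)}(q)\ne0 .
\end{equation}

Fix $s$. At $q$, take null covectors $\xi$ and $\xi'$ that belong to a past-optimal and an optimal ray, with $g(\xi,\xi')=-1$. Take a unit covector $e$ orthogonal to both. For small $\e>0$ put
\[
\xi_{1,2}=\e^{-2}\big(\xi\pm\e e+\tfrac12\e^2\xi'\big),\qquad\xi_3=-2\e^{-2}\xi,\qquad\xi_4=-\xi'.
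\]
These covectors are null and sum to zero. The first three rays are incoming. By Lemma \ref{lem:opt}(ii) and its time reversal, $q$ is the only common point of the four rays in $\overline M$. Lemma \ref{lem:int}(ii) gives $b_3^{(1)}=b_3^{(2)}$ on $W$.

By continuity, it suffices to prove \eqref{eq:Delta} when either $b_3(q)\ne0$ or $b_3$ vanishes near $q$. In the second case, Lemma \ref{lem:int}(ii) gives $(b_2^{(1)})^2=(b_2^{(2)})^2\neq0$ near $q$, so $b_2^{(1)}=\pm b_2^{(2)}$ there. In both cases Lemma \ref{lem:int}(iii) gives $I_1+I_2+I_3+I_4=0$. The first three rays are traversed with speed of order $\e^{-2}$, so $I_1,I_2,I_3=O(\e^2)$. As $I_4$ does not depend on $\e$, it vanishes. Thus the integral of $\Delta$ along the optimal ray from $q$ to $\cI^+$ is zero. The same holds when $q$ is moved slightly along this ray, and differentiation gives \eqref{eq:Delta}.

The set of $(q,s)$ in \eqref{eq:Delta} is open, so $\p_s\Delta=0$ on it. On its complement,
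\[
\p_s\Delta=b_2^{(1)}\p_su_{sf_*}^{(1)}-b_2^{(2)}\p_su_{sf_*}^{(2)}=0 .
\]
Hence $\Delta(q,s)=V_1(q)-V_2(q)$ on $W$. The same is true outside $I^+(p_-)$, where both solutions vanish. In case (a), the point $(x,0)$ is a limit of points of the set in \eqref{eq:Delta}, as in the proof of Lemma \ref{lem:three}. So $V_1(x)=V_2(x)$, and $x\in D$ was arbitrary.

In both cases we conclude that $\Delta=0$ on $\cD\cap I^-(x_+)$. There the two functions $\p_su_{sf_*}^{(j)}$ solve the same linear equation with the same source, so they agree. Integrating in $s$ gives $u^{(1)}_{sf_*}=u^{(2)}_{sf_*}$. By \eqref{eq:ext}, $\cF_1=\cF_2$ at the points $(q,u_{sf_*}(q))$, and these cover a neighborhood of $(x,0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mink}]
An inextendible causal curve leaves every compact set. Outside a compact set, $t$ is a time function and the speed of light is at most $2$. So the planes $\{t=\pm T\}$ are Cauchy surfaces for large $T$. Hence (b) holds and $D_j=\R^{1+3}$, and Theorem \ref{thm:main} applies.

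The linear part of \eqref{eq:gauge} says that $\square_{g_1}e^{-\gamma}=0$. Since there are no potentials, $e_j=1$ in Step 2, and Step 3 gives $\gamma=0$ in the distant past. By uniqueness for the Cauchy problem, $\gamma=0$ everywhere. The claim follows from \eqref{eq:gauge}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Take a solution of the linear scattering problem for $g_1$. Replace it in $\mathcal B$ by a solution for $g_2$ with the same Cauchy data on $\p\mathcal B$. The result solves the scattering problem for $g_2$ and has the same radiation fields. So Theorem \ref{thm:mink} gives an isometry $\Psi$. The corrections in Step 2 vanish in the distant past, so $\Psi$ is the identity there. On the connected set $\R^{1+3}\setminus\mathcal B$, both $\Psi$ and the identity are local isometries from $g_1$ to $g_2$. They agree on an open set, and hence on all of $\R^{1+3}\setminus\mathcal B$.
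\end{proof}

\appendix
\section{Energy inequality in the past of a front}

The following estimate is a form of those in \cite{KRS} and \cite{ORS2}. We use the notation of Lemma \ref{lem:comp} with $j=1$ and a fixed $k$, and we drop both indices. Put $K_s=K\cap\{\varphi\le s\}$ and $S_s=K\cap\{\varphi=s\}$. The surface $S_s$ is a graph over a set of points $y$, and we give it the measure $dy$.

\begin{lemma}\label{lem:energy}
There are $C$ and $\sigma_0$, depending only on $\Lambda$, such that for $\sigma\ge\sigma_0$ and $w\in C^2(K_s)$,
\begin{multline*}
\sigma\int_{K_s}e^{-2\sigma t}(|dw|^2+w^2)\,dx+\int_{S_s}e^{-2\sigma t}(|Lw|^2+w^2)\,dy\\
\le\frac C\sigma\int_{K_s}e^{-2\sigma t}|\hat Pw|^2dx+C_\sigma\sup_{K_0\cap K_s}(|dw|^2+w^2).
\end{multline*}
For $s=\varphi(x_*)$ we have $K_s=K$.
\end{lemma}

\begin{proof}
Let $X=-\operatorname{grad}t$ and $Q=dw\otimes dw-\frac12\hat g(dw,dw)\hat g$. The vector field
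\[
\mathcal J=e^{-2\sigma t}\big(-Q(X,\cdot)^\sharp+w^2X\big)
\]
is future-directed and causal, and $dt(\mathcal J)$ is comparable to $e^{-2\sigma t}(|dw|^2+w^2)$. The operator $\square_{\hat g}-\hat P$ is of first order, so
\[
\operatorname{div}\mathcal J\le e^{-2\sigma t}\big(-(c\sigma-C)(|dw|^2+w^2)+C|\hat Pw|\,|dw|\big).
\]
The function $\varphi$ is non-decreasing along future-directed causal curves. So $K_s$ is the region between $\{t=t_0\}$ and a Lipschitz graph, which consists of $S_s$ and a part of $\p J^-(x_*)$. The flux of $\mathcal J$ through $\p J^-(x_*)$ is non-negative. The flux density through the null surface $S_s$ is at least $ce^{-2\sigma t}(|Lw|^2+w^2)$. The divergence theorem and the Cauchy--Schwarz inequality finish the proof.
\end{proof}

\end{document}
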